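# Kesten's Cauchy law for every starting point and every polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha\in\mathbb T^d$ be random with an absolutely continuous law. We prove that for every $d\ge1$, every fixed polytope and every fixed starting point $x$, the discrepancy of $(x+n\alpha)_{n\le N}$, divided by $(\log N)^d$, converges to a Cauchy law with an explicit scale. For $d=1$ this answers a question of Kesten. For boxes it answers questions of Dolgopyat–Fayad and Fayad–Krikorian.

## 1. Introduction

Let $P\subset\mathbb R^d$ be a convex polytope with nonempty interior, and set
$$D_N(P,x,\alpha)=\#\{(n,z):1\le n\le N,\ z\in\mathbb Z^d,\ x+n\alpha+z\in P\}-N\operatorname{vol}P .$$
We write $\mathfrak C$ for a standard Cauchy variable, $\Rightarrow$ for convergence in law, $e(y)=e^{2\pi iy}$, and $L=\log N$.

### 1.1 Previous results

Kesten [K1, K2] proved that if $P$ is an interval and the **pair** $(\alpha,x)$ is uniform on $\mathbb T^2$, then $D_N/L\Rightarrow\sigma\mathfrak C$. He proved the same for $\sum_{n\le N}(\{x+n\alpha\}-\frac12)$. Borda [Bo] showed that the two scales are $1/(3\pi)$ and $1/(4\pi)$.

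Kesten asked whether these laws hold for a fixed $x$, and [Bo, §2] records the question as open. For the sawtooth sums with fixed $x$, Dolgopyat and Sarig [DS] obtained a Cauchy law by randomizing $N$ instead. Lorenzo-Laguno [LL] treated asymmetric logarithmic singularities, again with random $x$.

For $d\ge2$, Dolgopyat and Fayad [DF2] proved a Cauchy law for $D_N/L^d$ when $P$ is a box. They require $\alpha$, $x$, the side lengths, and a linear deformation of the box all to be random. A seminar abstract [S] announces work in progress that removes the randomness of the box. It does not mention fixed starting points or other polytopes. Almost sure bounds are due to Beck [Be] for boxes and to Wu [W] for triangles.

The following questions have been posed.

* Does the Cauchy law for boxes hold when the torus is fixed, or when $x$ is fixed? (Dolgopyat–Fayad [DF1, §3.2].)
* Does it hold for $x=0$ and a generic box, with only $\alpha$ random, and with a scale independent of the box? (Fayad–Krikorian [FK, Question 42].)

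We answer these questions and Kesten's affirmatively.

### 1.2 Results

Throughout, $\alpha$ has an arbitrary fixed density $\varrho\in L^1(\mathbb T^d)$, and nothing else is random.

We first define the scale of the limit. For $k\in\mathbb Z^d\setminus\{0\}$ whose coordinates have greatest common divisor $q$, put
$$\gamma(k)=\varphi(q)/q=\sum_{a\mid q}\mu(a)/a .$$
If $A$ is a Bohr almost periodic function on $\mathbb Z^d$, let $\mathrm M(A)$ be its mean, and let
$$\mathrm M^*(A)=\sum_{a\ge1}\mu(a)\,a^{-d-1}\,\mathrm M\big(A(a\,\cdot)\big).$$
This is the mean of $\gamma A$ over large cubes. Let $B_{d+1}$ be the 1-periodic Bernoulli function. For a finite atomic signed measure $\nu$ on $\mathbb T^d$, put
$$A_{\nu,x}(k)=\int_0^1\Big|\int\big[B_{d+1}(y+k\cdot(x-v))-B_{d+1}(k\cdot(x-v))\big]\,d\nu(v)\Big|\,dy,$$
$$\sigma(\nu,x)=\frac{2^{d-1}\pi}{(d!)^2\,(d+1)!}\;\mathrm M^*(A_{\nu,x}).$$

A *flag* $\mathcal F$ is a sequence of linear subspaces $W_1\subset\dots\subset W_d=\mathbb R^d$ with $\dim W_j=j$. For each flag fix an orthonormal basis with $W_j=\operatorname{span}(\mathbf e_1,\dots,\mathbf e_j)$.

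A chain of faces $\{v\}=F_0\subset F_1\subset\dots\subset F_d=P$ is *parallel* to $\mathcal F$ if each $F_j$ has direction space $W_j$. Its sign is $\prod_j\mathbf n_j\cdot\mathbf e_j=\pm1$, where $\mathbf n_j$ is the inner unit normal of $F_{j-1}$ in $F_j$. Let $\nu_{\mathcal F}$ be the sum, over the chains parallel to $\mathcal F$, of the sign times the unit mass at $v \bmod\mathbb Z^d$. Such signed sums go back to Hadwiger; compare [GL].

**Theorem A.** *For every $d\ge1$, every $P$ and every $x$,*
$$\frac{D_N(P,x,\alpha)}{(\log N)^d}\Rightarrow\sigma_P(x)\,\mathfrak C,\qquad \sigma_P(x)=\sum_{\mathcal F}\sigma(\nu_{\mathcal F},x).$$
*The scale is positive if and only if some $\nu_{\mathcal F}$ is nonzero. This holds whenever the vertices of $P$ are distinct modulo $\mathbb Z^d$.*

For each $x$, almost all boxes have the same scale; see (16).

**Theorem B.** *Let $f:\mathbb T\to\mathbb R$ have bounded variation and mean zero, and let $\nu$ be the atomic part of $df$. For every $x$,*
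$$\frac1{\log N}\sum_{n=1}^Nf(x+n\alpha)\Rightarrow\sigma(\nu,x)\,\mathfrak C .$$
*The scale is positive if and only if $f$ has a jump.*

In Kesten's two cases we obtain the following values.

| observable | starting point | scale |
|---|---|---|
| $\{y\}-\frac12$ | $x\notin\mathbb Q$ | $1/(4\pi)$ |
| $\{y\}-\frac12$ | $x=0$ | $1/(2\pi)$ |
| $1_{[0,r]}-r$, $0<r<1$ | $x\notin\mathbb Q+\mathbb Qr$ | $1/(3\pi)$ |
| $1_{[0,r]}-r$, $0<r<1$ | $x=0$ | $1/(2\pi)$ |

Both theorems follow from a result that assumes only a bound on Fourier coefficients. Fix a finite nonempty set $\mathfrak F$ of flags. With $\pi_W$ denoting orthogonal projection, put
$$w_{\mathcal F}(\xi)=\prod_{j=1}^d\frac1{\max(1,|\pi_{W_j}\xi|)},\qquad w=\max_{\mathcal F\in\mathfrak F}w_{\mathcal F},\qquad \mathcal K=\{k\in\mathbb Z^d\setminus\{0\}:w(k)\ge1/N\}.$$
For $d=1$ this gives $w(k)=1/|k|$. Call $f\in L^2(\mathbb T^d)$ *admissible* if it is real, has mean zero, and satisfies $|\hat f|\le w$. This class is invariant under translation. Define $S_Nf(\alpha)=\sum_{n=1}^Nf(n\alpha)$ and
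$$\Phi_k(y)=\sum_{m\ne0}\hat f(mk)\frac{e(my)-1}{2\pi im},$$
$$\sigma_N(f)=\frac{\pi}{2L^d}\sum_{k\in\mathcal K}\gamma(k)\int_0^1|\Phi_k(y)|\,dy,\qquad \beta_N(f)=-\frac1{2L^d}\sum_{k\in\mathcal K}\hat f(k).$$

**Theorem C.** *For each $t\in\mathbb R$, uniformly over admissible $f$,*
$$\int_{\mathbb T^d}\exp\big(itL^{-d}S_Nf\big)\,\varrho\,d\alpha=\exp\big(it\beta_N(f)-|t|\sigma_N(f)\big)+o(1).$$

By scaling, the theorem also applies when $|\hat f|\le Cw$. The centering can matter, as Sudler products show.

**Corollary D.** $\displaystyle\frac1{\log N}\log\prod_{n=1}^N|2\sin\pi n\alpha|\Rightarrow\frac12+\frac{21\,\zeta(3)}{4\pi^3}\,\mathfrak C .$

### 1.3 Method

We start from the central idea of [LL, §7], which builds on [DS, DF2]. One groups the Fourier modes according to their *prime harmonic*, discards the non-resonant groups, and recognizes the rest as a Poisson sum $\sum\Phi_j/\xi_j$, which is Cauchy.

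In [LL] and [DF2] the randomness of $x$ is used twice. It makes different harmonics orthogonal, or nearly so, and it randomizes the phases in the numerators. We replace both uses.

* In §3 we group the harmonics *before* estimating anything, by an exact identity with Ramanujan sums. This gives a sharp $L^2$ bound in $\alpha$ alone.
* In §4 we prove independence by a Lindeberg-type replacement. Each resonance has two scales in $\alpha$, one for its position and one for its phase, and we average these out from the finest to the coarsest. Only pair correlations are needed.

## 2. Preliminaries

The symbols $\mathbb E$ and $\|\cdot\|_p$ refer to Lebesgue measure on the torus. In §§2–3, implied constants depend only on $d$, $\mathfrak F$ and a fixed bump function. We always take $N$ large.

For $k\in\mathbb Z^d\setminus\{0\}$ and real $a\ge1$, the definition of $w$ gives
$$w(-k)=w(k)\le|k|^{-1},\qquad a^{-d}w(k)\le w(ak)\le a^{-1}w(k).\tag{1}$$
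Hence, for admissible $f$, the real function $\Phi_k$ satisfies
$$\|\Phi_k\|_\infty+\|\Phi_k'\|_{2}\ll w(k),\qquad\Phi_{-k}(y)=-\Phi_k(-y).\tag{2}$$

**Lemma 1.** *Let $n(k)$ be any one of $|k|$, $1/w(k)$, $|k|/w(k)$. For $R,H\ge1$,*
$$\sum_{k\ne0,\ R\le n(k)\le e^HR}w(k)\ll H(H+\log R)^{d-1}.$$
*Consequently $\sum_{0<|k|\le2N}w(k)\ll L^d$, and for $T\ge1$,*
$$\sum_{k\ne0}\min(w(k),1/T)^2\ll T^{-1}(\log2T)^{d-1}.\tag{3}$$

*Proof.* Fix $\mathcal F$ and consider the $k$ with $w(k)=w_{\mathcal F}(k)$. Sort them into *classes* according to the integers $0\le\ell_1\le\dots\le\ell_d$ defined by
$$2^{\ell_j}\le\max(1,|\pi_{W_j}k|)<2^{\ell_j+1}.$$
A class lies in the box $|k\cdot\mathbf e_j|<2^{\ell_j+1}$. It therefore has $O(2^{\sum\ell_j})$ elements and total weight $O(1)$.

Up to $O(1)$, the number $\log_2n(k)$ equals $\ell_d$, $\sum\ell_j$, or $\ell_d+\sum\ell_j$. So all $\ell_j$ are $O(H+\log R)$, and given $\ell_1,\dots,\ell_{d-1}$ there are $O(H)$ choices of $\ell_d$. This proves the first bound.

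In particular, the shell $e^j\le1/w(k)<e^{j+1}$ has $O(e^j(j+1)^{d-1})$ elements. Summing over $j\ge0$ gives (3). ∎

Choose one vector from each pair $\pm h$ of primitive vectors of $\mathbb Z^d$. The letter $h$ always denotes a chosen vector. Let $\mathcal K_+$ be the set of $k=qh\in\mathcal K$ with $q\ge1$. For such $k$ and a function $\Psi$ on $\mathbb R$, put
$$[\Psi]_k(\alpha)=\sum_{p\in\mathbb Z,\ (p,q)=1}\Psi(k\cdot\alpha-p).$$
This is a 1-periodic function of $h\cdot\alpha$. Unfolding shows that
$$\mathbb E[\Psi]_k=\gamma(k)\int_{\mathbb R}\Psi,\qquad \widehat{[\Psi]_k}(rh)=\frac{c_q(r)}q\,\hat\Psi(r/q)\quad(r\in\mathbb Z),\tag{4}$$
where $c_q(r)=\sum_{a\mid(q,r)}a\,\mu(q/a)$ is the Ramanujan sum.

We write $q\sim Q$ for $Q\le q<2Q$. A *block* is a nonempty set
$$\mathcal B=\{qh\in\mathcal K_+:q\sim Q\},$$
with $h$ fixed and $Q$ a power of 2. Put $w_{\mathcal B}=w(Qh)$. By (1), we have $w\asymp w_{\mathcal B}$ on $\mathcal B$ and $Q\le N$, so each $h$ has $O(L)$ blocks. By (1) and Lemma 1,
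$$Qw_{\mathcal B}\le1,\qquad\sum_{\mathcal B}Qw_{\mathcal B}\ll L^d,\qquad\sum_{\mathcal B}Qw_{\mathcal B}^2\ll1.\tag{5}$$

**Lemma 2.** *For $1\le Q\le N$, $X>0$ and $m\in\mathbb Z$,*
$$\sum_{r\in\mathbb Z}\Big(\sum_{q\sim Q,\ 0<|r-mNq|\le X}|c_q(r)|\Big)^2\ll XQ^2L^3+1_{m\ne0}\,Q^3 .$$

*Proof.* The left side is at most
$$\sum_{q,q'\sim Q}\ \sum_{a\mid q,\ a'\mid q'}aa'\,\#\{r:\ \operatorname{lcm}(a,a')\mid r,\ \ 0<|r-mNq|\le X,\ \ 0<|r-mNq'|\le X\}.$$
The cardinality is at most $2X/\operatorname{lcm}(a,a')+1$. The term $1$ is needed only if $m\ne0$ and $|q-q'|\le2X/N$.

The first term contributes
$$\ll XQ^2\sum_{a,a'<2Q}\frac{(a,a')}{aa'}\ll XQ^2L^3.$$
With $\sigma_1$ the sum-of-divisors function, the second contributes at most
$$(1+4X/N)\sum_{q<2Q}\sigma_1(q)^2\ll(1+X/N)Q^3\le Q^3+XQ^2.\qquad∎$$

For $k=qh$ and $0<\Delta<\frac12$, let $E(k,\Delta)$ be the set of $\alpha$ such that $|k\cdot\alpha-p|\le\Delta$ for some $p$ coprime to $q$. Its measure is at most $2\Delta$. The next lemma is the classical overlap estimate of Duffin and Schaeffer [DuS].

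**Lemma 3.** *For distinct $k,k'\in\mathcal K_+$, we have $|E(k,\Delta)\cap E(k',\Delta')|\le8\Delta\Delta'$.*

*Proof.* Write $k=qh$ and $k'=q'h'$. If $h\ne h'$, then $(h\cdot\alpha,h'\cdot\alpha)$ is uniform on $\mathbb T^2$, so the two events are independent.

If $h=h'$, we are intersecting intervals of radii $\Delta/q$ and $\Delta'/q'$ about reduced fractions $p/q$ and $p'/q'$, with $q\ne q'$. Two such intervals meet only if
$$0<|pq'-p'q|\le2qq'\max(\Delta/q,\Delta'/q').$$
The integer $pq'-p'q$ is a multiple of $\gcd(q,q')$, and each value arises from at most $\gcd(q,q')$ pairs with $0\le p<q$. So at most $4qq'\max(\Delta/q,\Delta'/q')$ pairs meet. Each contributes at most $2\min(\Delta/q,\Delta'/q')$. ∎

## 3. Reduction to resonances

Fix $0<\epsilon<\frac12$. Put $\delta_k=w(k)/L^d$, so that $\sum_{\mathcal K}\delta_k\ll1$.

### 3.1 Truncation

Let $f^\sharp$ be the part of $f$ with frequencies outside $\mathcal K$. If $nk=n'k'$, then $k=al$ and $k'=bl$ for some coprime $a,b\ge1$ and some $l\in\mathbb Z^d\setminus\{0\}$. Given $a$ and $b$, there are at most $N/\max(a,b)$ pairs $(n,n')\in[1,N]^2$. By symmetry we may take $a\le b$, and then $w(bl)\le(a/b)w(al)$. By (1) and (3),
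$$\|S_Nf^\sharp\|_2^2\le2\sum_{a\le b\le N}\frac{Na}{b^2}\sum_{l\neq0:\ al\notin\mathcal K}w(al)^2\ll N\sum_{a\le N}\frac1{a^2}\sum_{l\ne0}\min\Big(w(l),\frac aN\Big)^2\ll L^d .$$

Removing $f^\sharp$ does not change $\beta_N$. For $k\in\mathcal K$, it removes from $\Phi_k$ only terms with $|m|>(Nw(k))^{1/d}$. By Lemma 1, it therefore changes $\sigma_N$ by
$$\ll L^{-d}\sum_{\mathcal K}w(k)(Nw(k))^{-1/d}\ll L^{-1}.$$
So in proving Theorem C, **we may assume that $\hat f$ is supported in $\mathcal K$.**

### 3.2 Grouping by prime harmonics

Let $\phi(z)=\frac12(\operatorname{sgn}z-\operatorname{sgn}(z-N))$, with $\operatorname{sgn}0=0$, and let $\tilde S(\alpha)=\sum_{n\in\mathbb Z}\phi(n)f(n\alpha)$. Then
$$S_Nf=\tilde S+L^d\beta_N(f)+\tfrac12f(N\alpha),\tag{6}$$
and the last term is $O(1)$ in $L^2$.

For $k=qh$ and compactly supported $\psi$, define
$$T_k\psi(\alpha)=\sum_{r\in\mathbb Z}\frac{c_q(r)}q\,\psi(r/q)\,e(rh\cdot\alpha).$$
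By (4), $T_k\hat\Psi=[\Psi]_k$ when $\hat\Psi\in C_c^\infty$. Since $c_q$ is $q$-periodic, we also have $T_k(\psi(\cdot-mN))=e(mNk\cdot\alpha)\,T_k\psi$.

Expanding $f$ in its Fourier series gives
$$\tilde S=\sum_h\sum_{j\ne0}\hat f(jh)\sum_r1_{j\mid r}\,\phi(r/j)\,e(rh\cdot\alpha).$$
Insert the identity $1_{j\mid r}=|j|^{-1}\sum_{q\mid j}c_q(r)$ and write $j=mq$. This yields
$$\tilde S=\sum_{k\in\mathcal K_+}T_k\phi_k,\qquad\phi_k(z)=\sum_{m\ne0}\frac{\hat f(mk)}{2m}\big(\operatorname{sgn}z-\operatorname{sgn}(z-mN)\big).$$
Note that $\int\phi_k(z)e(z\theta)\,dz=\Phi_k(N\theta)/\theta$. By (1), we can also write
$$\phi_k=\sum_{m\in\mathbb Z}b_{k,m}\operatorname{sgn}(\cdot-mN),\qquad|b_{k,m}|\ll\frac{w(k)}{1+m^2}.$$

Fix a smooth even probability density $\eta$ supported in $\frac12\le|z|\le1$. Put $\chi=\hat\eta$ and $\kappa=\operatorname{sgn}-\operatorname{sgn}*\,\eta$. The function $\kappa$ is bounded, is supported in $[-1,1]$, and vanishes at $0$. We mollify $\phi_k$ with $\eta$ at the scale
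$$\tau_k=\min(\epsilon/\delta_k,\ N/2).$$
The result is the exact decomposition
$$\tilde S=\sum_{k\in\mathcal K_+}[\Psi_k]_k+\mathcal R,\qquad\Psi_k(\theta)=\chi(\tau_k\theta)\frac{\Phi_k(N\theta)}\theta,\tag{7}$$
where
$$\mathcal R=\sum_{m\in\mathbb Z}\sum_{k\in\mathcal K_+}b_{k,m}\,e(mNk\cdot\alpha)\,T_k\big(\kappa(\cdot/\tau_k)\big).$$

### 3.3 The non-resonant part

**Proposition 4.** $\|\mathcal R\|_2\ll\sqrt\epsilon\,L^d+L^{d/2}\log L$.

*Proof.* Since $\sum(1+m^2)^{-1}$ converges, it suffices to prove the bound for the inner sum, uniformly in $m$, with coefficients $|b_k|\le w(k)$.

Let $\psi(z)=\kappa(z)-\kappa(2z)$. This function is smooth and supported in $\frac14\le|z|\le1$. Choose an integer $J_0$ with $2^{J_0}\asymp L^{d+5}$, and split
$$\kappa(z)=\sum_{0\le j<J_0}\psi(2^jz)+\kappa(2^{J_0}z).$$
Let $Y_{\mathcal B,j}$ and $Y_{\mathcal B}^*$ be the corresponding parts of the sum over $k\in\mathcal B$.

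Because $\kappa(0)=0$ and $\tau_k\le N/2$, these functions have only frequencies $rh$ with $r\ne0$. Hence blocks with different $h$ are orthogonal. Put $\tau_{\mathcal B}=\tau_{Qh}$. Then $\tau_k\asymp\tau_{\mathcal B}$ on $\mathcal B$, and $\tau_{\mathcal B}$ is nondecreasing in $Q$.

*The smooth pieces.* Put $\tau=2^{-j}\tau_{\mathcal B}$. Since $\psi$ is the Fourier transform of a Schwartz function,
$$|Y_{\mathcal B,j}(\alpha)|\ll w_{\mathcal B}\,\tau\sum_{q\sim Q}\ \sum_{(p,q)=1}\big(1+\tau Q\,|h\cdot\alpha-p/q|\big)^{-2}.$$
Integrating gives $\|Y_{\mathcal B,j}\|_1\ll Qw_{\mathcal B}$. The fractions are reduced, so they are $(2Q)^{-2}$-separated. Therefore
$$\|Y_{\mathcal B,j}\|_\infty\ll w_{\mathcal B}\,\tau\,(1+Q/\tau)\le2^{-j}\epsilon L^d+1 .$$

Next we locate the frequencies $rh$ of $Y_{\mathcal B,j}$. If $m\ne0$, then $|r|\asymp|m|NQ$. If $m=0$, then $|r|\asymp2^{-j}Q\tau_{\mathcal B}$. In both cases this scale at least doubles when $Q$ doubles. So for fixed $j$, each frequency occurs in $O(1)$ blocks. By (5),
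$$\Big\|\sum_{\mathcal B}Y_{\mathcal B,j}\Big\|_2^2\ll\sum_{\mathcal B}\|Y_{\mathcal B,j}\|_1\|Y_{\mathcal B,j}\|_\infty\ll L^d(2^{-j}\epsilon L^d+1).$$
Summing the square roots over $j<J_0$ gives $O(\sqrt\epsilon L^d+L^{d/2}\log L)$.

*The last piece.* The coefficient of $Y^*_{\mathcal B}$ at $rh$ is
$$\ll\frac{w_{\mathcal B}}Q\sum_{q\sim Q,\ 0<|r-mNq|\le X}|c_q(r)|,\qquad\text{where }X\ll 2^{-J_0}Q\tau_{\mathcal B}\ll \frac{Q}{L^5w_{\mathcal B}}.$$
Lemma 2 gives $\|Y^*_{\mathcal B}\|_2^2\ll L^{-2}Qw_{\mathcal B}+Qw_{\mathcal B}^2$. Now use orthogonality in $h$, Cauchy–Schwarz over the $O(L)$ values of $Q$, and (5):
$$\Big\|\sum_{\mathcal B}Y^*_{\mathcal B}\Big\|_2^2\ll L\,(L^{d-2}+1)\ll L^d.\qquad∎$$

### 3.4 Trimming the resonant part

Let $\mathcal K_0=\{k\in\mathcal K_+:N\delta_k\ge L\}$. By Lemma 1,
$$\sum_{k\in\mathcal K_+\setminus\mathcal K_0}\delta_k\ll\frac{\log L}L.\tag{8}$$
For $k\in\mathcal K_+\setminus\mathcal K_0$ we have $\tau_k\ge\epsilon N/L$. By (2), $|\Phi_k(y)|\ll w(k)\min(1,|y|^{1/2})$. It follows that $\int|\Psi_k|\ll w(k)\log(L/\epsilon)$. By (4) and (8), these $k$ contribute $o(L^d)$ to (7) in $L^1$.

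For $k\in\mathcal K_0$ we have $\tau_k=\epsilon/\delta_k$. Writing $s=\theta/\delta_k$,
$$L^{-d}\Psi_k(\theta)=\frac{\chi(\epsilon s)}s\cdot\frac{\Phi_k(N\theta)}{w(k)} .$$
Choose a smooth even function $0\le\chi_1\le1$ that equals $1$ for $\epsilon\le|s|\le\epsilon^{-2}$ and is supported in $\epsilon/2\le|s|\le2\epsilon^{-2}$. Set
$$u_\epsilon(s)=\frac{\chi_1(s)\chi(\epsilon s)}s,\qquad X_k=\Big[\theta\mapsto u_\epsilon(\theta/\delta_k)\frac{\Phi_k(N\theta)}{w(k)}\Big]_k .$$

Inserting $\chi_1$ changes the sum in two regions. The change from $|s|<\epsilon$ is supported on a set of measure at most $2\epsilon\sum\delta_k\ll\epsilon$. The change from $|s|>\epsilon^{-2}$ has $L^1$ norm
$$\ll\sum_k\delta_k\int_{\epsilon^{-2}}^\infty\frac{ds}{\epsilon s^2}\ll\epsilon.$$
Combining these bounds with (6), (7) and Proposition 4, we obtain
$$\mathbb E\min\Big(1,\ \Big|L^{-d}S_Nf-\beta_N(f)-\sum_{k\in\mathcal K_0}X_k\Big|\Big)\ll\sqrt\epsilon+o(1)\tag{9}$$
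as $N\to\infty$, uniformly in $f$.

## 4. Independence of the resonances

By approximation in $L^1$, we may assume that $\varrho$ is smooth. In §§4.1–4.2, constants may also depend on $\epsilon$, $t$ and $\varrho$, but not on $f$.

### 4.1 The two scales

For $k\in\mathcal K_0$ put
$$g_k(s,y)=\exp\big(it\,u_\epsilon(s)\Phi_k(y)/w(k)\big)-1,\qquad\bar g_k(s)=\int_0^1g_k(s,y)\,dy,$$
$$Z_k=[g_k(\theta/\delta_k,N\theta)]_k,\qquad\bar Z_k=[\bar g_k(\theta/\delta_k)]_k,\qquad\mathsf m_k=\mathbb E\bar Z_k .$$
For large $N$, at most one $p$ contributes to each bracket at any given $\alpha$. Hence $1+Z_k=e^{itX_k}$. The quantities $1+\bar Z_k$ and $1+\mathsf m_k$ are averages of unimodular numbers, so they have modulus at most $1$.

Each of $Z_k,\bar Z_k,\mathsf m_k$ is $O(U_k)$, where
$$U_k=1_{E(k,\,2\epsilon^{-2}\delta_k)}+\delta_k.$$
By Lemma 3,
$$\mathbb EU_k+\mathbb EU_k^2\ll\delta_k,\qquad\mathbb E\,U_kU_{k'}\ll\delta_k\delta_{k'}\quad(k\ne k').\tag{10}$$

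Define the *position scale* $\lambda_k=|k|/\delta_k$ and the *phase scale* $\Lambda_k=N|k|$. They satisfy $1<\lambda_k<\Lambda_k\le N^2$.

The function $g_k$ vanishes for $|s|>2\epsilon^{-2}$, and it satisfies $|\partial_sg_k|\ll1$ and $|\partial_yg_k|\ll|\Phi_k'(y)|/w(k)$. Using (2), (4) and $N\delta_k\ge1$, we get
$$\|\nabla\bar Z_k\|_1\ll\delta_k\lambda_k,\qquad\|\nabla Z_k\|_1\ll\delta_k\Lambda_k.\tag{11}$$

### 4.2 The replacement argument

**Proposition 5.** $\displaystyle\mathbb E\Big[\varrho\prod_{k\in\mathcal K_0}(1+Z_k)\Big]=\prod_{k\in\mathcal K_0}(1+\mathsf m_k)+O(L^{-1/2})$.

*Proof.* Let $H=\sqrt L$, $R_j=e^{jH}$ and $J=\lceil2L/H\rceil$. Put
$$Z_k^{(j)}=\begin{cases}\mathsf m_k,&R_j<\lambda_k,\\ \bar Z_k,&\lambda_k\le R_j<\Lambda_k,\\ Z_k,&\Lambda_k\le R_j,\end{cases}\qquad G_j=\prod_{k\in\mathcal K_0}\big(1+Z_k^{(j)}\big).$$
The two products in the statement are $G_J$ and $G_0$. By Lemma 1 and (10),
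$$\|G_1-G_0\|_1\ll\sum_{0<|k|\le R_1}\delta_k\ll H/L.$$
So it suffices to prove
$$\mathbb E[\varrho\,(G_j-G_{j-1})]\ll1/L\qquad(2\le j\le J).\tag{12}$$

*Step 1: linearization.* Let $\mathcal A$ be the set of $k\in\mathcal K_0$ for which $\lambda_k$ or $\Lambda_k$ lies in $(R_{j-2},R_j]$. Lemma 1 gives $\sum_{\mathcal A}\delta_k\ll H/L$. The factors with $k\notin\mathcal A$ are the same in $G_j$ and $G_{j-1}$. Put
$$\Pi=\varrho\prod_{k\in\mathcal K_0\setminus\mathcal A}\big(1+Z_k^{(j)}\big).$$

If $|1+z_i|\le1$ for all $i$, then telescoping gives
$$\Big|\prod_i(1+z_i)-1-\sum_iz_i\Big|\le\sum_{i<i'}|z_i||z_{i'}|.$$
Apply this to the factors with $k\in\mathcal A$, and use (10). We obtain
$$\mathbb E[\varrho\,(G_j-G_{j-1})]=\mathbb E[\Pi\,(D'+D'')]+O(H^2/L^2),$$
where
$$D'=\sum_{R_{j-1}<\lambda_k\le R_j}(\bar Z_k-\mathsf m_k),\qquad D''=\sum_{R_{j-1}<\Lambda_k\le R_j}(Z_k-\bar Z_k).$$
The error term is $O(1/L)$. By (10) again, $\|D'+D''\|_2\ll1$.

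*Step 2: $\Pi$ varies slowly.* For $k\notin\mathcal A$, the function $Z_k^{(j)}$ is either a constant, or $\bar Z_k$ with $\lambda_k\le R_{j-2}$, or $Z_k$ with $\Lambda_k\le R_{j-2}$. Thus $\|\Pi\|_\infty\ll1$, and (11) gives $\|\nabla\Pi\|_1\ll R_{j-2}$.

Put $V=e^{H/2}R_{j-2}=e^{-H/2}R_{j-1}$. Fix a Schwartz function $\Theta$ on $\mathbb R^d$ with integral $1$ and with Fourier transform supported in the unit ball. Let $\Pi^\flat=\Pi*V^d\Theta(V\cdot)$. This function has frequencies of length at most $V$, and
$$\|\Pi^\flat\|_\infty\ll1,\qquad\|\nabla\Pi^\flat\|_\infty\ll V,\qquad\|\Pi-\Pi^\flat\|_2^2\ll\|\Pi-\Pi^\flat\|_1\ll\frac{\|\nabla\Pi\|_1}V\ll e^{-H/2}.$$
So replacing $\Pi$ by $\Pi^\flat$ costs $O(e^{-H/4})$.

*Step 3: the phases.* Let $a_k(s,y)=\int_0^y(g_k(s,y')-\bar g_k(s))\,dy'$. This function is periodic in $y$, vanishes for $|s|>2\epsilon^{-2}$, and satisfies $|a_k|+|\partial_sa_k|\ll1$. By the chain rule,
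$$Z_k-\bar Z_k=\frac{k\cdot\nabla}{N|k|^2}\big[a_k(\theta/\delta_k,N\theta)\big]_k-\frac1{N\delta_k}\big[(\partial_sa_k)(\theta/\delta_k,N\theta)\big]_k .$$
Both brackets have $L^1$ norm $O(\delta_k)$. Integrating the first term by parts, and using $N\delta_k\ge L$ in the second, gives
$$|\mathbb E[\Pi^\flat(Z_k-\bar Z_k)]|\ll\delta_k\,(V/\Lambda_k+1/L).$$
Hence $\mathbb E[\Pi^\flat D'']\ll e^{-H/2}+1/L$.

*Step 4: the positions.* The function $D'$ has mean zero, and only its frequencies of length at most $V$ contribute to $\mathbb E[\Pi^\flat D']$.

Let $k=qh$ occur in $D'$, let $\mathcal B$ be its block, and put $\delta_{\mathcal B}=w_{\mathcal B}/L^d$. By (4), the coefficient of $\bar Z_k$ at $rh$ is $O(\delta_{\mathcal B}|c_q(r)|/Q)$. If $|rh|\le V$, then
$$|r|\le\frac V{\lambda_k}\cdot\frac q{\delta_k}\ll e^{-H/2}\frac Q{\delta_{\mathcal B}}.$$
By Lemma 2 with $m=0$, the low-frequency part of the contribution of $\mathcal B$ to $D'$ has squared norm $O(e^{-H/2}L^3Q\delta_{\mathcal B})$. Orthogonality in $h$, Cauchy–Schwarz in $Q$, and (5) now give
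$$\mathbb E[\Pi^\flat D']\ll L^2e^{-H/4}.$$

Since $H=\sqrt L$, all these errors are $O(1/L)$. This proves (12). ∎

### 4.3 Proof of Theorem C

The function $u_\epsilon$ is odd, so (4) gives
$$\mathsf m_k=-\gamma(k)\,\delta_k\int_0^1I_\epsilon\big(t\Phi_k(y)/w(k)\big)\,dy,\qquad I_\epsilon(a)=\int_{\mathbb R}\big(1-\cos(au_\epsilon(s))\big)\,ds .$$
We have $|u_\epsilon(s)|\le1/|s|$, and $u_\epsilon(s)\to1/s$ as $\epsilon\to0$. By dominated convergence, uniformly for bounded $a$,
$$I_\epsilon(a)\longrightarrow\int_{\mathbb R}(1-\cos(a/s))\,ds=\pi|a| .$$
Together with (2) and (8), this yields
$$\lim_{\epsilon\to0}\ \limsup_{N\to\infty}\ \sup_f\Big|\sum_{k\in\mathcal K_0}\mathsf m_k+|t|\sigma_N(f)\Big|=0 .$$

Also $\sum\mathsf m_k^2\ll\sum\delta_k^2=o(1)$, so $\prod(1+\mathsf m_k)=\exp(\sum\mathsf m_k)+o(1)$. Combine this with Proposition 5 and (9). Letting $N\to\infty$ and then $\epsilon\to0$ proves Theorem C. ∎

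## 5. Polytopes

### 5.1 Where the weight is concentrated

For $\mathcal F\in\mathfrak F$ write $\xi_j=\xi\cdot\mathbf e_j$ and $\langle\xi\rangle=\xi_1\cdots\xi_d$. For $\mathbf s\in\{\pm1\}^d$, let $\Omega_{\mathcal F,\mathbf s}$ be the set of $\xi\in\mathbb R^d$ such that
$$\operatorname{sgn}\xi_j=s_j\ \ (j\le d),\qquad|\xi_1|\ge L,\qquad|\xi_{j+1}|\ge L|\xi_j|\ \ (j<d),\qquad|\langle\xi\rangle|\le N/2 .$$
On this set $|\pi_{W_j}\xi|=(1+O(L^{-2}))|\xi_j|$.

Let $\mathcal F'=(W_j')$ be another flag of $\mathfrak F$, and let $i(j)$ be the least $i$ with $W_j'\subset W_i$. The projection $\pi_{W_j'}$ kills $\mathbf e_i$ for $i>i(j)$, but does not kill $\mathbf e_{i(j)}$. Hence $|\pi_{W_j'}\xi|\asymp|\xi_{i(j)}|$ on $\Omega_{\mathcal F,\mathbf s}$. We have $i(j)\ge j$, with strict inequality for some $j$. Therefore
$$\prod_j|\pi_{W'_j}\xi|\gg L\,|\langle\xi\rangle|\qquad(\xi\in\Omega_{\mathcal F,\mathbf s},\ \mathcal F'\ne\mathcal F).\tag{13}$$
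For large $N$, it follows that the sets $\Omega_{\mathcal F,\mathbf s}$ are disjoint, that $w\asymp|\langle\xi\rangle|^{-1}$ on each of them, and that their lattice points belong to $\mathcal K$.

**Lemma 6.** *The points of $\mathcal K$ outside all the sets $\Omega_{\mathcal F,\mathbf s}$ have total weight $o(L^d)$. If $\Omega=\Omega_{\mathcal F,\mathbf s}$ and $A$ is almost periodic, then*
$$\frac{(d!)^2}{L^d}\sum_{k\in\Omega\cap\mathbb Z^d}\frac{A(k)}{|\langle k\rangle|}\to\mathrm M(A),\qquad\frac{(d!)^2}{L^d}\sum_{k\in\Omega\cap\mathbb Z^d}\frac{\gamma(k)A(k)}{|\langle k\rangle|}\to\mathrm M^*(A).$$

*Proof.* Use the classes from the proof of Lemma 1. A class lies in $\bigcup_{\mathbf s}\Omega_{\mathcal F,\mathbf s}$ if
$$2^{\ell_1}\ge L,\qquad2^{\ell_{j+1}-\ell_j}\ge4L\ \ (j<d),\qquad\sum\ell_j\le\log_2N-d-1.$$
Only $O(L^{d-1}\log L)$ classes that meet $\mathcal K$ violate one of these conditions. This proves the first claim.

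Let $\omega(\xi)=1_\Omega(\xi)/|\langle\xi\rangle|$. In the coordinates $y_j=\log|\xi_j|$, the measure $\omega\,d\xi$ is Lebesgue measure on the simplex
$$y_1\ge\log L,\qquad y_{j+1}\ge y_j+\log L,\qquad\sum y_j\le L-\log2 .$$
Its volume is $(1+o(1))L^d/(d!)^2$.

Near $\Omega$, a bounded displacement of $\xi$ changes $y$ by $O(1/L)$. So the oscillation of $\omega$ on a ball of fixed radius about $\xi$ is $O(\omega(\xi)/L)$, unless $y$ is within $O(1/L)$ of the boundary of the simplex. In that case it is $O(1/|\langle\xi\rangle|)$. The integral of the oscillation is therefore $O(L^{d-1})$. For each fixed $z\in\mathbb Z^d$ we deduce
$$\sum_k\omega(k)=(1+o(1))\frac{L^d}{(d!)^2},\qquad\sum_k|\omega(k+z)-\omega(k)|\ll L^{d-1}.$$
The second estimate gives $\sum_k\omega(k)e(k\cdot v)=o(L^d)$ for every fixed $v\notin\mathbb Z^d$. This proves the first limit for characters, and hence for all almost periodic $A$.

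For the second limit, write $\gamma=\sum_a\mu(a)a^{-1}1_{a\mathbb Z^d}$ and apply the first limit to each function $1_{a\mathbb Z^d}A$. By (1), the terms with $a>a_0$ contribute $O(\sum_{a>a_0}a^{-2})$ after normalization, uniformly in $N$. ∎

### 5.2 Proof of Theorem A

Let $\mathfrak F$ consist of the flags parallel to some chain of faces of $P$. Constants may now depend on $P$. Put
$$f(y)=\sum_{z\in\mathbb Z^d}1_P(x+y+z)-\operatorname{vol}P.$$
Then $D_N=S_Nf$, and $\hat f(k)=e(k\cdot x)\hat1_P(k)$ for $k\ne0$.

*Fourier coefficients.* We use the standard iteration of the divergence theorem; see for example [DLR]. If $F$ is a face with direction space $W$ and $\pi_W\xi\ne0$, then
$$\int_Fe(-\xi\cdot y)\,dy=\sum_{F'}\frac{\xi\cdot\mathbf n_{F'}}{2\pi i\,|\pi_W\xi|^2}\int_{F'}e(-\xi\cdot y)\,dy .\tag{14}$$
Here $F'$ runs over the facets of $F$, and $\mathbf n_{F'}\in W$ is the inner unit normal. Use (14) when $|\pi_W\xi|>1$, and the trivial bound otherwise. Induction on $\dim F$ gives $|\hat1_P|\ll w$. So Theorem C applies to $f$.

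Now let $k\in\Omega_{\mathcal F,\mathbf s}$ and $m\ne0$. Iterating (14) at $\xi=mk$ down to the vertices gives one term for each chain of faces. By (13), the chains not parallel to $\mathcal F$ contribute $O(L^{-1}|m|^{-d}|\langle k\rangle|^{-1})$. Thus, uniformly in $m$,
$$\hat f(mk)=\frac{a_{\mathcal F}(mk)+O(1/L)}{(2\pi im)^d\,\langle k\rangle},\qquad a_{\mathcal F}(k)=\int e(k\cdot(x-v))\,d\nu_{\mathcal F}(v).\tag{15}$$

*The centering.* By (15) with $m=1$ and Lemma 6,
$$L^{-d}\sum_{k\in\mathcal K}\hat f(k)\longrightarrow\sum_{\mathcal F}\frac{\mathrm M(a_{\mathcal F})}{(2\pi i)^d(d!)^2}\sum_{\mathbf s}s_1\cdots s_d=0 .$$
So $\beta_N(f)\to0$.

*The scale.* Recall that $\sum_{m\ne0}e(my)(2\pi im)^{-d-1}=-B_{d+1}(y)/(d+1)!$. Hence (15) gives
$$\int_0^1|\Phi_k|=\frac{A_{\nu_{\mathcal F},x}(k)+O(1/L)}{(d+1)!\,|\langle k\rangle|}\qquad(k\in\Omega_{\mathcal F,\mathbf s}).$$
The function $A_{\nu_{\mathcal F},x}$ depends continuously on the finitely many points $k\cdot(x-v)\in\mathbb T$, so it is almost periodic. Apply Lemma 6 and sum over $\mathcal F$ and the $2^d$ sign vectors. This gives $\sigma_N(f)\to\sigma_P(x)$. Theorem C and Lévy's continuity theorem now give the limit law.

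*Positivity.* Clearly $\sigma(0,x)=0$. Suppose that $\nu\ne0$. The first Fourier coefficient in $y$ of the function inside the absolute value shows that $A_{\nu,x}(k)\gg|\hat\nu(k)|$. So $\sqrt{A_{\nu,x}}$ is a nonzero, nonnegative almost periodic function, and its mean is positive.

The function $1/\gamma=\sum_a\mu^2(a)\varphi(a)^{-1}1_{a\mathbb Z^d}$ has bounded averages over the nonzero points of centered cubes. By Cauchy–Schwarz,
$$\mathrm M^*(A_{\nu,x})\gg\mathrm M\big(\sqrt{A_{\nu,x}}\big)^2>0.$$

Finally, consider two distinct chains parallel to the same flag. At the highest dimension where they differ, they pass through distinct parallel facets of one convex face. These facets are disjoint, so the chains end at different vertices. If the vertices of $P$ are distinct modulo $\mathbb Z^d$, there is therefore no cancellation in $\nu_{\mathcal F}$. ∎

**Remark.** Formula (15) is linear in $1_P$. The proof therefore applies unchanged to real linear combinations of indicators of convex polytopes. This covers nonconvex polyhedra. By the Cramér–Wold device, it also shows that the normalized discrepancies of finitely many pairs $(P_i,x_i)$ converge jointly to a symmetric 1-stable vector.

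### 5.3 Boxes

Let $P=v+\sum_{i=1}^d[0,1]u_i$ be a parallelepiped. It has $d!$ flags. For each of them, $\nu_{\mathcal F}$ is, up to sign, the alternating sum of the unit masses at the vertices.

Suppose that no nontrivial integer combination of $x-v,u_1,\dots,u_d$ lies in $\mathbb Q^d$. For each $x$, this holds for almost every axis-parallel box. Then $(k\cdot(x-v),k\cdot u_1,\dots,k\cdot u_d)$ equidistributes in $\mathbb T^{d+1}$ as $k$ runs over any $a\mathbb Z^d$. Hence
$$\sigma_P(x)=\frac{2^{d-1}\pi}{d!\,(d+1)!\,\zeta(d+1)}\int_{\mathbb T^{d+2}}\Big|\sum_{I\subset\{0,\dots,d\}}(-1)^{|I|}B_{d+1}\Big(z+\sum_{i\in I}y_i\Big)\Big|\,dy\,dz .\tag{16}$$
This positive constant depends only on $d$, which answers [FK, Question 42].

For $x=0$ and an anchored box $\prod[0,r_i]$ with all $r_i$ irrational, the same argument gives (16) with $z$ set equal to $0$ instead of being integrated.

## 6. The circle

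**Proof of Theorem B.** Write $df=\nu+\nu_c$, where $\nu_c$ has no atoms. The $k$-th Fourier coefficient of $f(x+\cdot)$ is
$$\frac{e(kx)\,(\hat\nu(k)+\hat\nu_c(k))}{2\pi ik},$$
so Theorem C applies. The partial Fourier sums of a function of bounded variation are uniformly bounded, so $\beta_N\to0$.

The measure $\nu_c$ changes $\sigma_N$ by
$$\ll\sum_{m\ge1}\frac1{m^2}\cdot\frac1L\sum_{1\le k\le N}\frac{|\hat\nu_c(mk)|}k .$$
By Wiener's lemma and partial summation, each term tends to $0$. By dominated convergence, so does the sum.

The atomic part gives exactly $\int_0^1|\Phi_k|=A_{\nu,x}(k)/(2|k|)$. The function $A_{\nu,x}$ is almost periodic, since it is a uniform limit of such functions for finitely supported measures. Lemma 6 now gives $\sigma_N\to\frac\pi2\mathrm M^*(A_{\nu,x})=\sigma(\nu,x)$. The positivity criterion was proved in §5.2. ∎

**The values in the table.** Note that $\mathrm M^*(1)=6/\pi^2$.

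For the sawtooth, $A_{\nu,x}(k)=\int_0^1|B_2(y)-B_2(kx)|\,dy$. This equals $1/6$ when $x=0$. For irrational $x$, its mean along every $a\mathbb Z$ is $\iint|B_2(y)-B_2(z)|\,dy\,dz=1/12$. The scales are therefore $1/(2\pi)$ and $1/(4\pi)$.

For the interval $[0,r]$, put $\ell(k)=\{kr\}(1-\{kr\})$. The function $y\mapsto B_2(y)-B_2(y-kr)$ is a triangular wave with an extremum at $y=0$. Its values are uniformly distributed on an interval of length $2\ell(k)$. So $A_{\nu,0}=\ell$.

If $x\notin\mathbb Q+\mathbb Qr$, then $kx$ equidistributes independently of $kr$ along every $a\mathbb Z$. Averaging over $kx$ replaces $A_{\nu,x}$ by $\frac23\ell$.

It remains to check that $\mathrm M^*(\ell)=1/\pi^2$; compare [Bo, §4]. Since $\ell(k)=\frac16-B_2(kr)$, we need $\mathrm M^*(B_2(r\,\cdot))=0$. This is clear for irrational $r$. If $r$ has denominator $n>1$, then
$$\mathrm M^*(B_2(r\,\cdot))=\frac1{6n^2}\sum_{a\ge1}\mu(a)\frac{(a,n)^2}{a^2}=0,$$
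because the Euler factor at each prime dividing $n$ vanishes. The scales are therefore $1/(2\pi)$ and $1/(3\pi)$. Integrating over $x$ recovers Kesten's two theorems, with Borda's constants.

**Proof of Corollary D.** The function $f(y)=\log|2\sin\pi y|$ has mean zero and coefficients $\hat f(k)=-1/(2|k|)$. Hence $\beta_N(f)\to\frac12$, and
$$\Phi_k(y)=-\frac1{2\pi|k|}\sum_{m\ge1}\frac{\sin2\pi my}{m^2}.$$
The sine series is Clausen's function, which is odd and is positive on $(0,\frac12)$. Termwise integration gives $\int_0^1|\Phi_k|=7\zeta(3)/(8\pi^2|k|)$. Therefore
$$\sigma_N(f)\to\pi\cdot\frac6{\pi^2}\cdot\frac{7\zeta(3)}{8\pi^2}=\frac{21\zeta(3)}{4\pi^3},$$
and Theorem C gives the result. ∎
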